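\documentclass[11pt]{amsart}

\usepackage{fullpage,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{Quantitative null-cobordism by descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  If a Riemannian $n$-manifold of bounded local geometry and volume $V$ is a
  boundary, how much volume is needed to fill it?  Chambers, Dotterrer, Manin
  and Weinberger proved that a polynomial in $V$ is enough, by estimating each
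  step of Thom's construction.  We give a short proof which needs no embedding,
  no Thom space and no homotopy groups.  It yields the stronger bound
  $V\exp(C(\log\log V)^n)$.

  The proof is a descent.  Controlled surgeries break any large manifold into
  components of volume at most $V^{1-1/(n+4)}$, and we repeat this until only
  finitely many kinds of component remain.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Cobordism theory can tell us that a closed manifold is a boundary while giving
little idea of what it bounds.  Gromov \cite{GrQHT} proposed to measure this gap
by volume.  A compact Riemannian manifold has \emph{bounded local geometry} if
its sectional curvatures lie in $[-1,1]$, its injectivity radius is at least
$1$, and its boundary, if any, has a product collar of width $1$.  The
\emph{complexity} of a compact smooth manifold is the infimum of the volumes of
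such metrics on it.  Gromov suggested that a null-cobordant manifold of
complexity $V$ always has a null-cobordism of complexity $O(V)$.  This is still
open; see \cite{Lim} for a recent account.

The main theorem of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} is a
bound $c_1(n)V^{c_2(n)}$, which Manin and Weinberger \cite{MW} improved to
$O(V^{1+\epsi})$ for every $\epsi>0$.  Both proofs follow Thom \cite{Thom}.  One
embeds the manifold in a sphere with a thick tubular neighborhood and finds a
nullhomotopy of the Thom map with controlled Lipschitz constant.  One then
approximates it simplicially, takes a PL transverse preimage, and smooths the
result.  Guth \cite{Guth} and Manin \cite{Plato} have since found much shorter
arguments for the nullhomotopy, which leave the other steps in place.

Here we work directly with manifolds.  Throughout the paper we write
$$\ell(V)=\log\log(V+16) \geq 1.$$
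\begin{thmA} \label{filling}
  Every closed (oriented) null-cobordant $n$-manifold of complexity $V$ bounds a
  compact (oriented) manifold of complexity at most
  $$V\exp\bigl(C(n)\,\ell(V)^n\bigr).$$
  In particular, this is at most $c(n,\epsi)V^{1+\epsi}$ for every $\epsi>0$.
\end{thmA}

The only homology computed in the proof is that of a simplex.  Even the finite
generation of the cobordism groups $\Omega_n$ is obtained along the way.  The
theorem of \cite{CDMW} on Lipschitz homotopies, which is the main tool there, is
neither used nor reproved.  What we import is three standard facts about metrics
of bounded curvature, listed in \S\ref{S:geo}.  Our constants come from
compactness arguments and are not explicit.

\subsection{Breaking a manifold into pieces}

The work goes into the following statement, in which $M$ need not be a boundary.
The notation $\geo(W) \leq C$ means that $W$ has bounded local geometry at scale
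$1/C$; it is defined in \S\ref{S:geo}.
\begin{thmA} \label{descent}
  For every $n \geq 1$ there are constants $C$ and $V_0$ with the following
  property.  Let $M$ be a closed (oriented) Riemannian $n$-manifold with
  $\geo(M) \leq 1$ and volume $V \geq V_0$.  Then there is an (oriented)
  Riemannian cobordism $W$ from $M$ to a manifold $M'$ such that
  \begin{enumerate}
  \item $\geo(W) \leq C$ and $\geo(M') \leq 1$;
  \item $W$ and $M'$ have volume at most $V\exp(C\ell(V)^{n-1})$;
  \item every component of $M'$ has volume at most $V^{1-1/(n+4)}$.
  \end{enumerate}
\end{thmA}
After about $\log\log V$ applications, all components have volume less than
$V_0$.  There are essentially finitely many such manifolds, and Theorem
\ref{filling} follows quickly.

\subsection{The case of surfaces}

The idea of Theorem \ref{descent} can be seen on an oriented surface $M$.  Cut
$M$ into cells of unit size, meeting three at a vertex, and paint them in $q$
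colors so that each color covers an area of about $V/q$.  We want to separate
the colors without greatly increasing the area of any one of them.

Regard the colors as the vertices of a simplex.  For each triangle $\sigma$ of
this simplex, let $z_\sigma$ count, with signs, the points where its three
colors meet.  If every $z_\sigma$ is zero, we can pair off the triple points and
join each pair by a tube painted in three stripes.  The colors then meet only
along circles.  Cutting along these and capping off with disks, we get a surface
whose components each have a single color, and so have area $O(V/q)$.

In general the numbers $z_\sigma$ form a $2$-cycle $z$ in the simplex.  Adding
to $M$ a small sphere, painted in four colors, changes $z$ by the boundary of a
tetrahedron.  So a $3$-chain filling $z$ tells us which spheres to add.  The
cone on $z$ from one vertex is a bad choice, since it puts the same color on
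every sphere.  Instead we take roughly a $1/q$ share of the cone from each
vertex.

\subsection{Outline of proof of Theorem \ref*{descent}}

In dimension $n$ the painting is a partition of unity, that is, a map from $M$
to some skeleton of the simplex.  We lower the dimension $d$ of this skeleton
one step at a time.  The preimages of the barycenters of the $d$-faces are
closed $(n-d)$-manifolds $F_\sigma$, whose classes form a $d$-cycle with
coefficients in $\Omega_{n-d}$.  We cancel this cycle using a filling which
treats all colors evenly (Section \ref{S:iso}).  By induction on $n$, each
$F_\sigma$ then bounds a manifold $N_\sigma$ of nearly the same volume.
Replacing $F_\sigma \times D^d$ by $N_\sigma \times S^{d-1}$ moves the map into
the $(d-1)$-skeleton (Section \ref{S:surgery}).  When $d=0$, the colors are
separated.

\subsection{Sources of the ideas}

Surgery on point preimages, skeleton by skeleton, is the geometric form of the
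Atiyah--Hirzebruch spectral sequence for bordism \cite{CF}.  It was made
quantitative by Cha \cite{Cha} and by Cha and Lim \cite{CL}, whose method is the
closest to ours.  They simplify a given map to the classifying space of a group,
and for null-cobordism \cite{CL} appeals to \cite{CDMW}.  Averaging cones over
their apex is the usual proof of isoperimetric inequalities in a simplex
\cite{MeWa,GrExp}.  Rounding is used to control integral cochains in \cite{CDMW}
and \cite{Guth}.  Achieving uniform transversality on one family of disjoint
balls at a time is a device of Donaldson \cite{Don}, and \cite{MW} combines the
same scheme with compactness.  What appears to be new is the use of an evenly
distributed map to a large simplex to make the manifold itself smaller, and the
resulting descent.

\section{Preliminaries}

This section sets up bounded geometry and the partitions of unity that play the
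role of paintings.  We treat the oriented case; for the unoriented case, ignore
all orientations.  A cobordism between Riemannian manifolds is always required
to induce the given metrics on its boundary.

\subsection{Bounded geometry} \label{S:geo}

\begin{defn}
  Let $W$ be a compact Riemannian manifold.  We write $\geo(W) \leq \beta$ if
  $\partial W$ has a neighborhood isometric to $\partial W \times [0,1/\beta]$,
  and the complete manifold $\widehat W$ obtained by attaching
  $\partial W \times (-\infty,0]$ has $\lvert\sec\rvert \leq \beta^2$ and
  injectivity radius at least $1/\beta$.
\end{defn}
Scaling such a metric by $\beta$ gives bounded local geometry.  The condition
$\geo \leq \beta$ survives gluing along isometric boundary components,
\emph{with the same $\beta$}, because every ball of radius $1/\beta$ in the
result is isometric to a ball in one of the $\widehat W$.

A quantity is \emph{bounded} if it has an upper bound depending only on $n$ and
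on the bounds assumed in the statement at hand.  Such a bound never depends on
the volume, or on the number $q$ of colors.  A positive quantity is of
\emph{definite size} if its reciprocal is bounded, and $x \lesssim y$ means
$x \leq Cy$ with $C$ bounded.  A manifold or metric is \emph{bounded} if $\geo$
is bounded.  \emph{$C^\infty$-bounded} means that the derivatives of each order
are bounded.  Two metrics are \emph{close} if they are bilipschitz with bounded
constant and the difference of their Levi-Civita connections is a bounded
tensor.  For example, a metric is close to its rescaling by a fixed factor.

We use the following classical facts.
\begin{enumerate}[label=(R\arabic*)]
\item \label{R:inj} For complete manifolds of bounded curvature, a lower bound
  on the injectivity radius is equivalent to a lower bound on the volumes of
  unit balls \cite[\S4]{CGT}.  So a metric of bounded curvature is bounded if it
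  is boundedly bilipschitz to a bounded metric.
\item \label{R:smooth} Every bounded metric on a closed manifold is close to a
  bounded metric whose curvature has bounded covariant derivatives of each order
  \cite{BMR}, \cite[Thm.~1.12]{CFG}.  The latter metric is $C^\infty$-bounded in
  normal coordinates on balls of definite radius \cite{Eich}.
\item \label{R:compact} Every sequence of closed connected $n$-manifolds with
  $\geo \leq 1$ and $\vol \leq V_0$ has a subsequence whose metrics, pulled back
  by diffeomorphisms to a single manifold, converge in $C^1$ \cite{Pet,GW}.
  Consequently this class has a finite subset such that every member, after an
  orientation-preserving diffeomorphism, is close to a member of the subset.
\end{enumerate}
The next lemma lets us pass to a close metric whenever we like.
\begin{lem} \label{lem:cyl}
  If $g_0$ and $g_1$ are close bounded metrics on a closed manifold $M$, then
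  there is a bounded cobordism from $(M,g_0)$ to $(M,g_1)$ of volume
  $\lesssim \vol(M,g_0)$.
\end{lem}
\begin{proof}
  Put $G_i=dt^2+g_i$.  Give $M \times [0,3]$ the metric
  $G=(1-\chi(t))G_0+\chi(t)G_1$, where $\chi$ is a fixed smooth step from $0$ to
  $1$ taking place in $[1,2]$.  By \ref{R:inj} it is enough to bound the
  curvature of $G$.  In coordinates, the curvature tensor of any metric $g$ is
  $S(\partial^2g)$ plus a polynomial in $g$, $g^{-1}$ and $\partial g$, where
  $S$ is a fixed linear map.  At the center of normal coordinates for $G_0$,
  this polynomial is bounded for each of $G_0$, $G_1$ and $G$.  Hence both
  $S(\partial^2G_i)$ are bounded there, and $S(\partial^2G)$ is a convex
  combination of them plus bounded terms.
\end{proof}

\subsection{Partitions of unity} \label{S:part}

Let $M$ be a closed bounded $n$-manifold, and let $r$ be of definite size and
small compared to the injectivity radius.  A \emph{net} is a maximal
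$r$-separated set $\{x_i\} \subset M$.  The balls $B(x_i,r)$ cover $M$.  By
volume comparison there are $\lesssim \vol M$ of them, and each $B(x_i,2r)$
meets boundedly many of the others.  So the balls $B(x_i,2r)$ can be sorted
greedily into boundedly many families of disjoint balls.  Using one fixed
function of $\dist(x_i,\cdot)/r$, choose smooth bumps $\rho_i:M \to [0,1]$ which
equal $1$ on $B(x_i,r)$ and are supported in $B(x_i,2r)$.

Let $\Delta \subset \RR^q$ be the standard simplex, whose vertices
$1,\ldots,q$ we call \emph{colors}.
\begin{defn}
  A \emph{$d$-partition} on $M$ is a map $\ph=(\ph_1,\ldots,\ph_q)$ from $M$ to
  the $d$-skeleton $\Delta^{(d)}$ whose coordinates have bounded Lipschitz
  constants.  Its \emph{load} is $\max_v\vol\{\ph_v>0\}$.
\end{defn}
Note that $\vol M$ is at most $q$ times the load.  Any assignment of colors
$v(i)$ to the points of a net gives a $d$-partition with $d$ bounded, namely
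\begin{equation} \label{eq:net}
  \ph_v=\sum_{v(i)=v}\rho_i \Big/ \sum_i \rho_i.
\end{equation}

Let $\ph$ be a $d$-partition, $d \geq 1$.  Homotope it within $\Delta^{(d)}$ to
be transverse to the barycenter of each $d$-face $\sigma$.  The preimage of this
barycenter is a closed $(n-d)$-manifold $F_\sigma$, which is empty if $d>n$.
Orient it so that its tubular neighborhood $F_\sigma \times D^d$ is oriented
like $M$.  The chain
$$z(\ph)=\sum_\sigma [F_\sigma]\,\sigma \in C_d(\Delta;\Omega_{n-d})$$
depends only on the homotopy class of $\ph:M \to \Delta^{(d)}$, and is additive
under disjoint union.

Moreover, $z(\ph)$ is a cycle.  To see this, delete the open tubes around the
$F_\sigma$ and push the image of the rest of $M$ radially into
$\Delta^{(d-1)}$.  A transverse preimage of the barycenter of a $(d-1)$-face
$\tau$ is then a null-cobordism of $\bigsqcup_{\sigma \supset \tau} \pm F_\sigma$,
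where the signs are the incidence numbers.

\section{Isoperimetry for chains in a simplex} \label{S:iso}

Here we fill a cycle in $\Delta$ without overusing any color.  Let $G$ be a
finitely generated abelian group.  Write it as a sum of cyclic groups, and let
$\lvert\cdot\rvert$ be the word norm for the corresponding generators.  For a
simplicial chain $c=\sum c_\sigma\sigma$ with coefficients in $G$, put
$$\lVert c \rVert=\max_v \sum_{\sigma \ni v} \lvert c_\sigma \rvert.$$
\begin{lem} \label{lem:fill}
  Every cycle $z \in C_d(\Delta;G)$, $d \geq 1$, is the boundary of a chain $c$
  with
  $$\lVert c \rVert \leq C(G,d)\bigl(\lVert z \rVert+q^{d+2}\bigr).$$
\end{lem}
\begin{proof}
  We may assume that $G$ is cyclic.  Write $w*y$ for the cone on a chain $y$
  from the vertex $w$, with $w*\sigma=0$ when $w \in \sigma$.  If $y$ is a
  $d$-cycle, then $\partial(w*y)=y$.  Each vertex lies in at most $q^{d+1}$
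  faces of dimension $d+1$, so for finite $G$ we can take $c=1*z$.

  For $G=\ZZ$, divide with remainder: $1*z=qb+r$, where the coefficients of $r$
  lie in $[0,q)$.  Put $y=\partial b$, so that $z=qy+\partial r$.  Then
  $$c=r+\sum_{w=1}^q w*y$$
  has boundary $z$.  We have $\lVert r \rVert \leq q^{d+2}$, and hence
  $q\lVert y \rVert=\lVert z-\partial r \rVert \leq \lVert z \rVert+(d+1)q^{d+2}$.
  At a given vertex $v$, each cone $w*y$ with $w \neq v$ contributes at most
  $\lVert y \rVert$, and the cone $v*y$ contributes at most
  $\sum_\sigma \lvert y_\sigma \rvert \leq q\lVert y \rVert$.  Therefore
  $\lVert c \rVert \leq q^{d+2}+2q\lVert y \rVert
  \leq 2\lVert z \rVert+(2d+3)q^{d+2}$.
\end{proof}

\section{Building bounded surgeries} \label{S:surgery}

We now check that two ordinary constructions, transversality and surgery, can be
carried out with bounded geometry.  In this section $d \geq 1$ is bounded and
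$q>d$.

Identify each $d$-face of $\Delta$ affinely with one fixed regular simplex in
$\RR^d$, which is centered at $0$ and contains the ball of radius $3$.  Let
$B_\delta$ be the closed ball of radius $\delta$ about $0$.  For each $\delta$,
fix a metric $h_\delta$ on $\RR^d$ which in polar coordinates is a product
$S^{d-1} \times [\delta/3,\infty)$ outside $B_{\delta/3}$.

\begin{lem} \label{lem:trans}
  Let $M$ be a closed bounded $n$-manifold with a $d$-partition $\ph$ of load at
  most $A$.  We can replace the metric by a close bounded one, and $\ph$ by a
  $d$-partition with the same cycle $z(\ph)$ and with load $\lesssim A$, so that
  the following holds for some $\delta$ of definite size.  For every $d$-face
  $\sigma$, the preimage of $B_\delta \subset \sigma$ is isometric to
  $F_\sigma \times (B_\delta,h_\delta)$, where $F_\sigma$ is closed and bounded
  and $\ph$ is the projection.  Moreover, for every color $v$,
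  \begin{equation} \label{eq:fibers}
    \sum_{\sigma \ni v} \vol F_\sigma \lesssim A.
  \end{equation}
\end{lem}
\begin{proof}
  We will change $\ph$ without enlarging any of the sets $\{\ph_v>0\}$.  The
  linear homotopy from the old map to the new one then stays in $\Delta^{(d)}$,
  so $z(\ph)$ is unchanged.  The load changes only because the metric does.

  \emph{Smoothing.}  Pass to the metric given by \ref{R:smooth}.  At each point
  some $\ph_v$ is at least $1/(d+1)$, and so is positive on a ball of definite
  radius.  We can therefore color a fine enough net so that $\ph_{v(i)}>0$ on
  $B(x_i,2r)$.  Replacing $\ph$ by \eqref{eq:net}, we may assume that it is
  $C^\infty$-bounded.

  \emph{Transversality.}  Let $U \subset M$ be the preimage of the open
  $d$-faces, and view $\ph|_U$ as a map $\psi:U \to \RR^d$.  Its transversality
  to $0$ is measured by
  $$\theta_\psi(x)=\lvert\psi(x)\rvert+\min_{\lvert w \rvert=1}
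  \lvert w \circ d\psi_x \rvert,$$
  where $w$ ranges over unit covectors on $\RR^d$.  Adding a map $u$ to $\psi$
  changes $\theta_\psi$ by at most $\lvert u \rvert+\lvert du \rvert$.  Take a
  new net, and keep only those $x_i$ for which $B(x_i,r)$ meets
  $\{\lvert\psi\rvert \leq 1\}$.  For small enough $r$, the corresponding balls
  $B(x_i,2r)$ lie in $\{\lvert\psi\rvert \leq 2\}$.  Sort them into a bounded
  number $m$ of families of disjoint balls.

  Let $\mathcal{K}$ be the set of maps $\psi-\sum\rho_ia_i$, where
  $a_i \in \RR^d$ and $\lvert a_i \rvert \leq 1$.  We claim that for every
  $\epsi>0$ there is an $\eta>0$, depending only on $\epsi$ and our bounds, with
  this property: for each $f \in \mathcal{K}$ and each $i$, there is an
  $a \in \RR^d$ with $\lvert a \rvert<\epsi$ and $\theta_{f-a} \geq \eta$ on
  $B(x_i,r)$.  Indeed, by Arzel\`a--Ascoli, the restrictions of these maps to
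  the closed balls, read in normal coordinates, lie in a $C^\infty$-compact set
  which depends only on our bounds.  For each member of that set, Sard's theorem
  gives a regular value $a$ with $\lvert a \rvert<\epsi$.  This $a$ works, with
  some $\eta>0$, on a whole $C^1$-neighborhood of the member.  Finitely many of
  these neighborhoods cover the set, which proves the claim.

  Now treat the families in turn.  At stage $k$, apply the claim with
  $\epsi=\epsi_k$ to the current map, and subtract $u_k=\sum\rho_ia_i$, summed
  over the $k$th family.  This makes $\theta_\psi \geq \eta_k$ on the balls
  $B(x_i,r)$ of that family.  We choose $\epsi_k \leq 1$ of definite size, but
  so small that
  $$\lvert u_k \rvert+\lvert du_k \rvert \leq
  2^{-k-1}\min(1,\eta_1,\ldots,\eta_{k-1}).$$
  At the end, $\theta_\psi \geq 4\delta$ on all of $U$, where
  $\delta=\frac18\min(1,\eta_1,\ldots,\eta_m)$ is of definite size.  Since
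  $\psi$ has moved by at most $1/2$, and only where $\lvert\psi\rvert \leq 2$,
  it still defines a $d$-partition with the same sets $\{\ph_v>0\}$.

  \emph{Product structure.}  On the compact set $\psi^{-1}(B_{2\delta})$, the
  differential $d\psi$ has the $C^\infty$-bounded right inverse
  $d\psi^*(d\psi\,d\psi^*)^{-1}$.  By the implicit function theorem,
  $F=\psi^{-1}(0)=\bigsqcup F_\sigma$ is, at a definite scale, locally the graph
  of a $C^\infty$-bounded function.  So its induced metric $g_F$ is bounded.
  Using the right inverse to lift the rays from $0$, we identify
  $\psi^{-1}(B_{2\delta})$ with $F \times B_{2\delta}$ in such a way that $\psi$
  is the projection.  This identification and its inverse are
  $C^\infty$-bounded, as they come from solving ODEs with $C^\infty$-bounded
  coefficients for bounded time.  With a cutoff function of $\psi$, interpolate
  between $g_F+h_\delta$ on $F \times B_\delta$ and the old metric outside
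  $F \times B_{2\delta}$.  The result is $C^\infty$-bounded in the old normal
  coordinates and boundedly bilipschitz to the old metric.  So it is close to
  the old metric, and bounded by \ref{R:inj}.

  Finally, the tubes $F_\sigma \times B_\delta$ with $\sigma \ni v$ are disjoint
  and lie in $\{\ph_v>0\}$.  This gives \eqref{eq:fibers}.
\end{proof}

\begin{lem} \label{lem:surgery}
  Let $M$ and $\ph$ satisfy the conclusion of Lemma \ref{lem:trans}, with load
  at most $A$.  Suppose that each $F_\sigma$ is the boundary of a bounded
  manifold $N_\sigma$, and that $\sum_{\sigma \ni v} \vol N_\sigma \leq A$ for
  every color $v$.  Then there is a bounded cobordism of volume $\lesssim qA$
  from $M$ to a manifold with a $(d-1)$-partition of load $\lesssim A$.
\end{lem}
\begin{proof}
  Let $D=(B_{2\delta/3},h_\delta)$, a disk with collared boundary $S^{d-1}$.
  Form
  $$W=\bigl(M \times [0,1]\bigr) \cup \bigsqcup_\sigma \bigl(N_\sigma \times D\bigr)$$
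  by gluing $\partial N_\sigma \times D$ to $F_\sigma \times D \times \{1\}$.
  The product metrics on the pieces fit together smoothly, apart from a corner
  along $F_\sigma \times S^{d-1} \times \{1\}$.  Out to a definite distance from
  the corner, $W$ is the product of $F_\sigma \times S^{d-1}$ with three
  quadrants of the flat plane.  Replace this last factor by a fixed surface
  $\Sigma$ with smooth collared boundary, which agrees with the three quadrants
  outside a small neighborhood of the origin.  Now every ball of a certain
  definite radius in $\widehat W$ is isometric to a ball in $M \times \RR$, in
  $\widehat N_\sigma \times \widehat D$, or in
  $F_\sigma \times S^{d-1} \times \widehat\Sigma$.  So $W$ is bounded, and
  $\vol W \lesssim \vol M+\sum\vol N_\sigma \lesssim qA$.

  The outgoing boundary of $W$ consists of
  $M \setminus \bigsqcup (F_\sigma \times D)$ and the manifolds
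  $N_\sigma \times S^{d-1}$, joined along necks whose length has been changed by
  a bounded factor.  On the first piece, compose $\ph$ with radial projection
  from the barycenters of the $d$-faces:
  $$\ph'_v=\frac{\max(\ph_v-\mu,0)}{1-(d+1)\mu},$$
  where $\mu$ is the $(d+1)$st largest coordinate of $\ph$.  The denominator is
  of definite size, so $\ph'$ has bounded Lipschitz constants.  On the neck over
  $\sigma$, the map $\ph'$ factors through a map $S^{d-1} \to \partial\sigma$,
  and we use the same map to extend it over $N_\sigma \times S^{d-1}$.  The
  result is a $(d-1)$-partition.  The set $\{\ph'_v>0\}$ lies in the union of
  $\{\ph_v>0\}$ and the $N_\sigma \times S^{d-1}$ with $\sigma \ni v$, so the
  load is $\lesssim A$.
\end{proof}

\section{Quantitative cobordism by descent}

For the induction we need a form of Theorem \ref{filling} which keeps the metric
on the boundary and also bounds the size of a cobordism class.
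\begin{thm} \label{thm:main}
  For every $n \geq 0$, the group $\Omega_n$ is finitely generated.  Fix a word
  norm on it as in Section \ref{S:iso}.  For every $\beta$ there is a
  $C=C(n,\beta)$ such that the following hold for every closed Riemannian
  $n$-manifold $M$ with $\geo(M) \leq \beta$ and volume $V$.
  \begin{enumerate}
  \item $\lvert[M]\rvert \leq V\exp(C\ell(V)^n)$.
  \item If $[M]=0$, then $M$ is the boundary of a Riemannian manifold $W$ with
    $\geo(W) \leq C$ and $\vol W \leq V\exp(C\ell(V)^n)$.
  \end{enumerate}
\end{thm}
To deduce Theorem \ref{filling}, choose a metric of bounded local geometry on
$M$ whose volume is at most twice the complexity, apply (2), and scale $W$ by
$C$.  The last sentence of Theorem \ref{filling} holds because the complexity of
a nonempty closed manifold is of definite size.

We prove Theorems \ref{descent} and \ref{thm:main} together, by induction on
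$n$.  For $n=0$ the volume counts points, and Theorem \ref{thm:main} follows by
joining them in pairs with intervals.  So let $n \geq 1$, and assume Theorem
\ref{thm:main} in all smaller dimensions.  In each of those dimensions, fix
Riemannian manifolds representing the chosen generators of the cobordism group.

\subsection{Proof of Theorem \ref*{descent}}

Let $V$ be large, and put $q=\lfloor V^{1/(n+3)} \rfloor$.  Write
$x \lessapprox y$ if $x \leq y\exp(C\ell(V)^{n-1})$ for a bounded $C$.  Suppose
that $F$ is a closed bounded manifold of dimension less than $n$ with
$\vol F \lessapprox V$.  Then $\ell(\vol F) \lesssim \ell(V)$, so the inductive
hypothesis gives:
\begin{itemize}
\item[($*$)] $\lvert[F]\rvert \lessapprox \vol F$, and if $[F]=0$, then $F$ is
  the boundary of a bounded manifold of volume $\lessapprox \vol F$.
\end{itemize}

Color a net in $M$ as evenly as possible with $q$ colors.  Each color is used
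$\lesssim V/q$ times, so \eqref{eq:net} is a $d$-partition of load
$\lesssim V/q$, for some $d$ depending only on $n$.  We now lower $d$ to zero.

Suppose that $M_d$ is a closed bounded $n$-manifold with a $d$-partition $\ph$
of load $\lessapprox V/q$, where $d \geq 1$.  By Lemma \ref{lem:trans} and
($*$), we have $\lVert z(\ph) \rVert \lessapprox V/q$.  Then $z(\ph)=\partial c$
for a chain $c$ with
$$\lVert c \rVert \lessapprox V/q.$$
Indeed, for $d \leq n$ this follows from Lemma \ref{lem:fill}, since
$q^{d+2} \leq V/q$, and for $d>n$ we have $z(\ph)=0$ and take $c=0$.

For each $(d+1)$-face $\tau$, let $P_\tau$ be a disjoint union of
$\lvert c_\tau \rvert$ of the fixed generators, suitably oriented, which
represents $-c_\tau$.  Set
$$\widetilde M=M_d \sqcup \bigsqcup_\tau \bigl(P_\tau \times S^d\bigr).$$
Extend $\ph$ over $P_\tau \times S^d$ using a fixed Lipschitz homeomorphism
$S^d \to \partial\tau$ of degree one.  The extended partition has load
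$\lessapprox V/q$, and its cycle is $z(\ph)-\partial c=0$.  A cylinder on $M_d$,
together with the manifolds $P_\tau \times D^{d+1}$ for a fixed collared metric
on the disk, is a bounded cobordism from $M_d$ to $\widetilde M$ of volume
$\lessapprox V$.

Now apply Lemma \ref{lem:trans} to $\widetilde M$, using Lemma \ref{lem:cyl} to
change the metric.  This time every $F_\sigma$ is null-cobordant.  By ($*$) and
\eqref{eq:fibers}, we have $F_\sigma=\partial N_\sigma$ with $N_\sigma$ bounded
and $\sum_{\sigma \ni v}\vol N_\sigma \lessapprox V/q$ for every $v$.  Lemma
\ref{lem:surgery} then gives a bounded cobordism of volume $\lessapprox V$ to a
manifold $M_{d-1}$ with a $(d-1)$-partition of load $\lessapprox V/q$.

The number of steps depends only on $n$, so all constants remain bounded.  We
arrive at a manifold $M_0$ with a $0$-partition.  Such a partition is locally
constant, so each component of $M_0$ has volume at most the load.  By Lemma
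\ref{lem:cyl} we can rescale $M_0$ by a bounded factor to get a manifold $M'$
with $\geo(M') \leq 1$.  The whole cobordism is bounded, and both it and $M'$
have volume $\lessapprox V$.  The components of $M'$ have volume
$\lessapprox V/q$.  Since $\exp(C\ell(V)^{n-1})=V^{o(1)}$, this is at most
$V^{1-1/(n+4)}$ once $V$ exceeds some $V_0(n) \geq 2$. \qed

\subsection{Proof of Theorem \ref*{thm:main}}

By Lemma \ref{lem:cyl} we may rescale and assume that $\geo(M) \leq 1$.  Apply
Theorem \ref{descent} to each component of $M$ of volume at least $V_0$, then to
each such component of the result, and so on.  After $k$ rounds, every component
has volume less than $V_0$ or at most $V^{(1-1/(n+4))^k}$.  So the process stops
after $\lesssim \ell(V)$ rounds.

No component ever has volume greater than $V$.  Hence in each round, the new
cobordism and the new manifold have volume at most $\exp(C\ell(V)^{n-1})$ times
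that of the previous manifold.  All the cobordisms satisfy $\geo \leq C$ with
the same $C$, and so their union does as well.  Thus $M$ is joined, by a bounded
cobordism of volume at most
$$X=V\exp\bigl(C'\ell(V)^n\bigr),$$
to a manifold with $\lesssim X$ components, each with $\geo \leq 1$ and volume
less than $V_0$.  By \ref{R:compact} and Lemma \ref{lem:cyl}, at a further cost
of $\lesssim X$ we may assume that these components come from a finite list
$E_1,\ldots,E_s$ of Riemannian manifolds depending only on $n$.

Every closed manifold has a metric with $\geo \leq 1$, so the classes $[E_i]$
generate $\Omega_n$.  Write $\Omega_n$ as a sum of cyclic groups, generated by
Riemannian manifolds $P_1,\ldots,P_t$ of orders $m_j \leq \infty$.  Once and for
all, choose the following manifolds, with collared metrics extending the given
ones on their boundaries:
\begin{itemize}
\item a cobordism from each $E_i$ to a disjoint union of copies of the
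  $\pm P_j$;
\item a null-cobordism of each $P_j \sqcup -P_j$;
\item a null-cobordism of $m_j$ copies of $P_j$, whenever $m_j<\infty$.
\end{itemize}
There are finitely many of these, so they are bounded and have bounded volume.
Attaching those of the first kind leaves a disjoint union of $\lesssim X$ copies
of the $\pm P_j$.  This proves (1).

If $[M]=0$, cap off as many pairs $P_j \sqcup -P_j$ as possible.  No copies of
$\pm P_j$ remain if $m_j=\infty$.  Otherwise the remaining copies have the same
orientation and their number is divisible by $m_j$, so we can cap them off in
groups of $m_j$.  The result is a bounded null-cobordism of $M$ of volume
$\lesssim X$.  This proves (2) and completes the induction. \qed

\end{document}
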